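# Noncommutative universal lattices are acylindrically hyperbolic, and sandwich classification fails over a simple ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $E_n(\mathbb Z\langle x_1,\dots,x_r\rangle)$ is acylindrically hyperbolic for all $n\ge3$ and $r\ge2$. This answers a question of Mimura and Osin. In every characteristic we also construct a simple ring $R$, generated by three elements, such that $E_n(R)$ has a non-abelian free normal subgroup for every $n\ge 3$. So the sandwich classification fails inside the elementary group, and the projective elementary group of a simple ring need not be simple. Both results follow from one criterion. It is sharp for finitely generated graded domains, and it also applies to unitary groups and to group rings of acylindrically hyperbolic groups.

## 1. Introduction

Rings are associative with $1\ne0$. The group $E_n(R)\le GL_n(R)$ is generated by the elementary transvections $t_{ij}(r)$. We write $Z$ for the centre of $GL_n(R)$, which consists of the scalar matrices given by central units. For $G\le GL_n(R)$ we put $PG=G/(G\cap Z)$. A group is *acylindrically hyperbolic* if it has a non-elementary acylindrical action on a Gromov hyperbolic space [Os].

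### What was known

Let $n\ge3$. The *sandwich classification* asserts that every subgroup $H\le GL_n(R)$ normalized by $E_n(R)$ satisfies
$$E_n(R,I)\le H\le C_n(R,I)$$
for some ideal $I$. Here $E_n(R,I)$ is the normal closure in $E_n(R)$ of the $t_{ij}(r)$ with $r\in I$, and $C_n(R,I)$ is the preimage of the centre of $GL_n(R/I)$.

It holds in the stable range (Bass [Ba]), for commutative rings (Wilson [Wi], Golubchik [Go1]), and for rings finite over their centre (Vaserstein [Va]). It also holds for weakly Noetherian algebras over infinite fields [Go2], under certain linear dependence conditions [St], and for exchange rings [P4].

Preusser made the classification effective for classical groups over commutative rings [P1, P2], and for $GL_n$ over several noncommutative classes [P3]. For example, over a commutative ring each $t_{kl}(\sigma_{ij})$ with $i\neq j$ is a product of eight elementary conjugates of $\sigma^{\pm1}$.

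In the other direction, Gerasimov [Ge] found a ring for which the group $GE_n(R)$ generated by elementary and diagonal matrices is a proper free factor of $GL_n(R)$. The kernel of the retraction onto $GE_n(R)$ violates the classification, but it meets $E_n(R)$ trivially. I know of no earlier counterexample inside $E_n(R)$.

A problem in the tenth issue of the Kourovka Notebook [KN] asks for a proof of the following weak form of the classification: either $H\supseteq E_n(R)$, or $[H,E_n(R)]$ is trivial modulo some ideal $I\ne R$. This would imply that $PE_n(R)$ is simple whenever $R$ is simple.

The groups $E_n(\mathbb Z\langle x_1,\dots,x_r\rangle)$ with $n\geq3$ are called *noncommutative universal lattices*. Ershov and Jaikin-Zapirain [EJ] proved that they have property (T). Mimura [Mi] proved that, for finitely generated commutative $R$, the group $E_n(R)$ has the stronger property (TT)/T and hence is not acylindrically hyperbolic. He and Osin asked whether *some* noncommutative universal lattice is acylindrically hyperbolic. This question, and the question whether these groups have (TT)/T, are recorded as open in [Mi, §4].

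### New results

**Theorem A.** Let $k$ be a commutative domain and $n,r\ge2$. Then $PE_n(k\langle x_1,\dots,x_r\rangle)$ and $PGL_n(k\langle x_1,\dots,x_r\rangle)$ are acylindrically hyperbolic. In particular, every noncommutative universal lattice with $r\ge2$ is acylindrically hyperbolic and fails (TT)/T.

**Theorem B.** In every characteristic there is a simple domain $R$, generated as a ring by three elements, with the following properties for all $n\ge3$.

1. $PE_n(R)$ is acylindrically hyperbolic.
2. $E_n(R)$ has a non-abelian free normal subgroup, and it has $2^{\aleph_0}$ normal subgroups.
3. Every countable group embeds in a quotient of $E_n(R)$.

This disproves the statement in the Kourovka problem. The failure occurs in every finite rank $n\geq 3$, although the stable group $\bigcup_nE_n(R)$ is simple by [Ba].

For graded domains we determine exactly when transvections can be extracted.

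**Theorem C.** Let $R=\bigoplus_{i\ge0}R_i\ne R_0$ be a graded domain, finitely generated as an algebra over its centre, and let $n\ge3$. The following are equivalent.

- (a) $R$ is neither a left nor a right Ore domain.
- (b) $PE_n(R)$ is acylindrically hyperbolic.
- (c) Some non-central normal subgroup of $E_n(R)$ contains no nontrivial elementary transvection.

**Theorem D.** Let $\Gamma$ be an acylindrically hyperbolic group with no nontrivial finite normal subgroup, and let $k$ be a commutative domain. Then $PE_n(k\Gamma)$ and $PGL_n(k\Gamma)$ are acylindrically hyperbolic for all $n\ge2$.

Theorem 5.2 is a unitary version. It shows that the extraction of root elements in [P1, P2] can fail over noncommutative rings even for elementary $\sigma$.

### Method

Preusser's extraction starts from a linear dependence among the entries of a row. Over a free algebra there are rectangular matrices of every shape with no dependence on either side, even among leading terms. Block unipotent matrices built from them behave like the two unipotent subgroups of $SL_2(k[t])$. We show that a suitable product of them has a contracting axis.

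The three-term recurrence we use is the continuant recurrence familiar from Cohn's work on $GL_2$ [Co]. The search for a contracting axis is modelled on [AK] and [CW]. The use of injective spaces to study contraction follows [SZ].

## 2. Expanding matrices

A *length function* on a ring $R$ is a map $\ell\colon R\to[0,\infty)\cup\{-\infty\}$ such that

- $\ell(r)=-\infty$ if and only if $r=0$;
- $\ell(r+s)\le\max(\ell(r),\ell(s))$ and $\ell(rs)\le\ell(r)+\ell(s)$;
- $\ell(z)=0$ for every central unit $z$.

The length of a matrix is the largest length of its entries. The same two inequalities hold for matrices, and
$$\ell(B)<\ell(A)\ \Longrightarrow\ \ell(A\pm B)=\ell(A).\tag{2.1}$$

Let $a>0$. A $p\times q$ matrix $m$ is *$a$-expanding* if
$$\ell(\varphi mv)\ge\ell(\varphi)+\ell(v)+a$$
for all rows $\varphi$ with $p$ entries and all columns $v$ with $q$ entries. The same inequality then holds for arbitrary matrices $\varphi,v$ of compatible sizes. Taking identity matrices gives $\ell(mv)\ge\ell(v)+a$ and $\ell(\varphi m)\ge\ell(\varphi)+a$.

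Call a ring with a length function *expansive* if

- **(E1)** some $2\times2$ matrix is $a$-expanding for some $a>0$;
- **(E2)** the centralizer of some finite set $F\subset R$ is the centre of $R$.

Condition (E2) holds whenever $R$ is finitely generated as an algebra over its centre.

**Main Theorem.** Let $R$ be expansive, $n\ge2$, and $E_n(R)\le G\le GL_n(R)$. Then $PG$ is acylindrically hyperbolic.

**Lemma 2.1.**

1. A submatrix of an $a$-expanding matrix is $a$-expanding.
2. The product of an $a$-expanding and an $a'$-expanding matrix is $(a+a')$-expanding.
3. If $m$ is $a$-expanding and $\ell(s)<a$, then $m+s$ is $a$-expanding.
4. Under (E1), $a$-expanding $p\times q$ matrices exist for all $p,q,a$.

*Proof.* Parts 1 and 2 follow from the definition, and part 3 follows from (2.1).

For part 4, let $(x_i)$ and $(x'_j)$ be expanding columns with constants $a$ and $a'$. Then
$$\ell\Big(\sum_{i,j}\varphi_{ij}x_ix'_jv\Big)\ge\max_j\ell\Big(\sum_i\varphi_{ij}x_i\Big)+\ell(v)+a'\ge\ell(\varphi)+\ell(v)+a+a'.$$
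So the column $(x_ix'_j)$, indexed by pairs $(i,j)$, is expanding. Starting from a column of the matrix in (E1) and using part 1, we get expanding columns of every size. Rows are treated in the same way. Now multiply an expanding column, a high power of an expanding $1\times1$ matrix, and an expanding row. ∎

## 3. A three-term recurrence

Let $R$ have a length function, and let $n=p+q$ with $p,q\ge1$. Put
$$e_j=\operatorname{diag}(I_p,0)\ \ (j\text{ even}),\qquad e_j=\operatorname{diag}(0,I_q)\ \ (j\text{ odd}).$$
An element of $e_{j+1}\mathrm{Mat}_n(R)e_j$ is supported on one off-diagonal block. We call it $a$-expanding if that block is $a$-expanding.

Throughout this section, fix $1$-expanding elements $m_j\in e_{j+1}\mathrm{Mat}_n(R)e_j$ for $j\in\mathbb Z$. Note that $m_j^2=0$. Define $g_j\in GL_n(R)$ for all $j\in\mathbb Z$ by
$$g_0=1,\qquad g_j=g_{j-1}(1-m_j).$$

For a column $v$ and a row $\varphi$ with $n$ entries, put
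$$v_j=e_jg_j^{-1}v,\qquad \varphi_j=\varphi g_je_{j+1}.$$
Since $e_jm_j=0=m_je_{j+1}$, we also have $v_j=e_jg_{j-1}^{-1}v$ and $\varphi_j=\varphi g_{j-1}e_{j+1}$. Therefore
$$g_j^{-1}v=v_j+v_{j+1},\qquad v_{j+1}=v_{j-1}+m_jv_j,\tag{3.1}$$
$$\varphi g_j=\varphi_j+\varphi_{j+1},\qquad\varphi_{j+1}=\varphi_{j-1}-\varphi_jm_j.\tag{3.2}$$
Multiplying gives $\varphi v=\varphi_jv_{j+1}+\varphi_{j+1}v_j$. Substituting either recurrence, we get
$$\varphi v=-\varphi_jm_jv_j+\varphi_{j-1}v_j+\varphi_jv_{j+1}
=\varphi_jm_jv_j+\varphi_{j+1}v_j+\varphi_jv_{j-1}.\tag{3.3}$$

The lengths along each of these sequences first fall and then rise.

**Lemma 3.1.** Let $x$ be a nonzero row or column, and put $\lambda_j=\ell(x_j)$. There is a unique integer $\tau(x)$ such that
$$\lambda_{j+1}<\lambda_j\ \text{ for }j<\tau(x),\qquad\lambda_{j-1}\le\lambda_j\ \text{ for }j>\tau(x).$$
For $j\ne\tau(x)$ we have $x_j\neq0$, and
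$$\lambda_j\ge|j-\tau(x)|-1,\qquad\max(\lambda_j,\lambda_{j+1})\le\lambda_j+\ell(m_j).\tag{3.4}$$

*Proof.* By (3.1) and (3.2), no two consecutive $x_j$ vanish. Suppose that one of $\lambda_{j-1},\lambda_{j+1}$ is at most $\lambda_j$. Then $x_j\ne0$. By the recurrence and (2.1), the other one lies in $[\lambda_j+1,\ \lambda_j+\ell(m_j)]$.

Hence the set $J=\{j:\lambda_j\le\lambda_{j+1}\}$ is closed under $j\mapsto j+1$. If $J$ were $\mathbb Z$ or empty, then all $\lambda_j$ would be non-negative and would decrease by at least $1$ at each step in one direction. This is impossible. So $\tau(x)=\min J$ exists, and all the assertions follow from the first paragraph. ∎

**Lemma 3.2.** Let $\varphi$ be a nonzero row and $v$ a nonzero column. If the integer $j$ lies strictly between $\tau(\varphi)$ and $\tau(v)$, then
$$\ell(\varphi v)\ge|\tau(\varphi)-\tau(v)|-1,\tag{3.5}$$
$$\ell(\varphi v)\ge\ell(\varphi g_j)+\ell(g_j^{-1}v)-2\ell(m_j).\tag{3.6}$$
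In particular, $\varphi v\in\{0,1\}$ implies $|\tau(\varphi)-\tau(v)|\le1$.

*Proof.* If $\tau(\varphi)<j<\tau(v)$, use the first expression in (3.3). If $\tau(v)<j<\tau(\varphi)$, use the second. In either case the last two terms have length at most $\ell(\varphi_j)+\ell(v_j)$, which is finite. The first term has length at least $\ell(\varphi_j)+\ell(v_j)+1$. By (2.1),
$$\ell(\varphi v)\ge\ell(\varphi_j)+\ell(v_j)+1.$$
The two parts of (3.4) now give (3.5) and (3.6). ∎

For $h,h'\in GL_n(R)$ define
$$d(h,h')=\ell(h^{-1}h')+\ell(h'^{-1}h),\qquad \pi(h)=\tau(\text{first column of }h).$$
Then $d$ is a left-invariant pseudometric. It satisfies $d(h,zh)=0$ for $z\in Z$, and $d(g_{j-1},g_j)=2\ell(m_j)$. The map $\pi$ will serve as a projection onto the path $(g_j)$.

**Lemma 3.3.**

1. $\pi(g_j)=j+1$ for even $j$.
2. $|\pi(h)-\pi(h')|\le d(h,h')+2$.
3. If $\pi(h)+3\le j\le\pi(h')-3$, then $d(h,h')\ge d(h,g_j)+d(g_j,h')-4\ell(m_j)$.

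*Proof.* For even $j$, the first column $v$ of $g_j$ has $v_{j+1}=0$. This gives part 1.

The product of a row of $h^{-1}$ with a column of $h$ is $0$ or $1$. By Lemma 3.2, every row of $h^{-1}$ has $\tau$ within $1$ of $\pi(h)$. Consequently every column of $h$ has $\tau$ within $2$ of $\pi(h)$.

Let $\varphi$ be a row of $h^{-1}$ and $v$ the first column of $h'$. By (3.5), $|\tau(\varphi)-\tau(v)|\le\ell(h^{-1}h')+1$. This gives part 2.

In part 3, inequality (3.6) applies to every row of $h^{-1}$ and every column of $h'$. Taking maxima gives
$$\ell(h^{-1}h')\ge\ell(h^{-1}g_j)+\ell(g_j^{-1}h')-2\ell(m_j).$$
It also applies with $h$ and $h'$ interchanged. Add the two inequalities. ∎

The next lemma will control coarse stabilizers.

**Lemma 3.4.** Let $\alpha+2\le\beta$, and suppose that $m_j$ is $a$-expanding for $\alpha<j\le\beta$. Let $\kappa\in GL_n(R)$ and put $\kappa_j=g_j^{-1}\kappa g_j$. If $\ell(\kappa_\alpha)<a$ and $\ell(\kappa_\beta)<a$, then
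$$\kappa_{\alpha+1}=\dots=\kappa_{\beta-1},$$
and this matrix commutes with $m_j$ for $\alpha+2\le j\le\beta-1$.

*Proof.* Put $P_j=e_jg_j^{-1}g_\alpha$. By (3.1),
$$g_j^{-1}g_\alpha=P_j+P_{j+1},\qquad P_{j+1}=P_{j-1}+m_jP_j.$$
Since $P_\alpha=e_\alpha$ and $P_{\alpha+1}=e_{\alpha+1}$, induction gives $0\le\ell(P_{j-1})\le\ell(P_j)$ for $j>\alpha$.

Put $A_j=e_j\kappa_je_j$ and $B_j=e_j\kappa_je_{j+1}$. Multiply the identity $\kappa_jg_j^{-1}g_\alpha=g_j^{-1}g_\alpha\kappa_\alpha$ on the left by $e_j$. This gives
$$B_jm_jP_j=P_j\kappa_\alpha-A_jP_j-B_jP_{j-1}.$$
Suppose that $\alpha<j\le\beta$ and $\ell(A_j)<a$. If $B_j\ne0$, then the left side has length at least $\ell(B_j)+\ell(P_j)+a$, while each term on the right is strictly shorter. So $B_j=0$.

When $B_j=0$, the matrix $\kappa_j$ is block triangular of the same shape as $1+m_j$. Hence
$$\kappa_{j-1}=(1-m_j)\kappa_j(1+m_j)\tag{3.7}$$
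has the same diagonal blocks as $\kappa_j$, and $e_j\kappa_{j-1}e_{j+1}=0$. In particular, the bound on the diagonal blocks passes from $\kappa_j$ to $\kappa_{j-1}$.

By descending induction from $j=\beta$, these conclusions hold for all $\alpha<j\le\beta$. Thus for $\alpha<j<\beta$ the matrix $\kappa_j$ is block diagonal, with the diagonal blocks of $\kappa_\beta$. The commutation statement now follows from (3.7). ∎

## 4. The hyperbolicity criterion

We use two published results.

**Contracting elements** ([BBF, Theorems H and I], the latter due to Osin [Os]). Let a group $\Lambda$, not virtually cyclic, act isometrically on a geodesic metric space $X$. Let $g\in\Lambda$ and $o\in X$, and put $O=\langle g\rangle o$. Assume the following.

- The map $i\mapsto g^io$ is a quasi-isometric embedding.
- (Contraction.) The nearest point projections to $O$ of balls disjoint from $O$ have uniformly bounded diameter.
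- (WPD.) For all $x\in X$ and $\varepsilon>0$ there is $M>0$ such that only finitely many elements of $\Lambda$ move both $x$ and $g^Mx$ by at most $\varepsilon$.

Then $\Lambda$ is acylindrically hyperbolic.

**Injective hulls** (Isbell; see [La, §§2–3]). Every metric space $Y$ embeds isometrically in a geodesic space $X$, its injective hull. Every isometric group action on $Y$ extends to $X$. Moreover,
$$d(\xi,y)=\sup_{y'\in Y}\big(d(y',y)-d(y',\xi)\big)\qquad(\xi\in X,\ y\in Y).\tag{4.1}$$

**Theorem 4.1.** Let $R$ have a length function. Let $M_0\subseteq e_1\mathrm{Mat}_n(R)e_0$ and $M_1\subseteq e_0\mathrm{Mat}_n(R)e_1$ be additive subgroups such that

- (i) each $M_i$ contains an $a$-expanding element for every $a>0$;
- (ii) there are finite sets $S_i\subset M_i$ such that the centralizer of $S_0\cup S_1$ in $GL_n(R)$ is $Z$.

If $G\le GL_n(R)$ contains $1+M_0$ and $1+M_1$, then $PG$ is acylindrically hyperbolic.

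*Proof.* **Step 1: the element $g$.** Choose $1$-expanding elements $x_i\in M_i$, and put
$$L=\max(\ell(x_0),\ell(x_1)),\qquad C=16L.$$
Choose $a>32L+1$ such that $a>\ell(s)$ for all $s\in S_0\cup S_1$. Choose $a$-expanding elements $y_i\in M_i$, and put $W_i=\{y_i\}\cup(y_i+S_i)$. By Lemma 2.1(3), every element of $W_i$ is $a$-expanding.

Take a large even number $T\ge10$ and a $T$-periodic sequence $(m_j)$ such that

- $m_j=x_{j\bmod2}$ for $|j|\le3$;
- $m_j\in W_{j\bmod2}$ for $4\le j\le T-4$;
- every element of $W_0\cup W_1$ equals some $m_j$ with $5\le j\le T-5$.

Apply Section 3 to this sequence and put $g=g_T\in G$. Then $g_{j+iT}=g^ig_j$. By Lemma 3.3,
$$\pi(g^i)=iT+1,\qquad d(g^i,g^{i'})\ge|i-i'|T-2.\tag{4.2}$$

We also have the following. *If $\pi(h)\le iT\le\pi(h')$ and $\pi(h')-\pi(h)\ge6$, then*
$$d(h,h')\ge d(h,g^i)+d(g^i,h')-C.\tag{4.3}$$
Indeed, some integer $j\in[\pi(h)+3,\pi(h')-3]$ satisfies $|j-iT|\le3$. For this $j$ we have $\ell(m_j)\le L$ and $d(g_j,g^i)\le6L$, so Lemma 3.3(3) gives (4.3). Note that $C$ does not depend on $a$.

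Let $Y$ be the metric space obtained from $(GL_n(R),d)$ by identifying points at distance zero. Let $X$ be its injective hull. The group $PG$ acts on $Y$, and hence on $X$. We denote points of $Y$ by matrices representing them. By (4.2), the orbit $O=\{g^i:i\in\mathbb Z\}$ is quasi-isometrically embedded. In particular, every point of $X$ has a nearest point in $O$.

**Step 2: contraction.** Call $h\in GL_n(R)$ a *witness* for $(\xi,i)\in X\times\mathbb Z$ if
$$d(h,g^i)\ge d(h,\xi)+d(\xi,g^i)-1.$$
Witnesses exist by (4.1). Put $D=d(1,g)$, and fix an integer $K\ge3$ with $KT-2>C+2D+1$.

*Claim.* Let $g^r$ be a nearest point of $O$ to $\xi$, and let $h$ be a witness for $(\xi,i)$. If $i\ge r+K$, then $\pi(h)<(i-1)T$. If $i\le r-K$, then $\pi(h)>(i+1)T$.

Suppose that $i\ge r+K$ and $\pi(h)\ge(i-1)T$. Apply (4.3) to the pair $(g^r,h)$ at the point $g^{i-1}$. We obtain
$$\begin{aligned}d(h,g^r)&\ge d(h,g^i)+d(g^i,g^r)-C-2D\\&\ge d(h,\xi)+d(\xi,g^i)+d(g^i,g^r)-C-2D-1.\end{aligned}$$
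On the other hand,
$$d(h,g^r)\le d(h,\xi)+d(\xi,g^r)\le d(h,\xi)+d(\xi,g^i).$$
So $d(g^i,g^r)\le C+2D+1$. This contradicts (4.2) and the choice of $K$. The second assertion is proved in the same way, using the pair $(h,g^r)$ and the point $g^{i+1}$. This proves the claim.

Now let $\xi'$ lie in a ball centred at $\xi$ and disjoint from $O$, so that $d(\xi,\xi')\le d(\xi,O)$. Let $g^r$ and $g^{r'}$ be nearest points to $\xi$ and $\xi'$.

Suppose that $r'\ge r+2K$. Put $i=r+K$, and take witnesses $h$ for $(\xi,i)$ and $h'$ for $(\xi',i)$. By the claim, (4.3) applies to $(h,h')$ at $g^i$. Hence
$$\begin{aligned}d(h,\xi)+d(\xi,\xi')+d(\xi',h')&\ge d(h,g^i)+d(g^i,h')-C\\&\ge d(h,\xi)+d(\xi,g^i)+d(g^i,\xi')+d(\xi',h')-C-2.\end{aligned}$$
Since $d(\xi,\xi')\le d(\xi,g^i)$, we get $d(g^i,\xi')\le C+2$. Therefore $d(g^i,g^{r'})\le2C+4$, and (4.2) bounds $r'-r$ independently of $\xi$ and $\xi'$. The case $r'\le r-2K$ is symmetric. This proves the contraction condition.

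**Step 3: WPD.** Let $\varepsilon>0$, and choose $N$ with $NT\ge T+\varepsilon+9$. Let $\Sigma$ be the set of $h\in G$ that move both $g^{-N}$ and $g^N$ by at most $\varepsilon$. It suffices to show that $\Sigma$ is finite modulo $Z$. Indeed, conjugation by $g^N$ then gives the WPD condition at the point $1$, and the triangle inequality gives it at every point of $X$.

Colour $h\in\Sigma$ by the integer parts of the four numbers
$$d(g^{\pm N},hg^i),\qquad i=0,1.$$
These numbers are at most $\varepsilon+d(g^{\pm N},g^i)$, so there are finitely many colours. Let $h,h'\in\Sigma$ have the same colour. We show that $\kappa=h^{-1}h'$ lies in $Z$.

Put $h_\pm=h^{-1}g^{\pm N}$. Then $d(h_\pm,g^{\pm N})\le\varepsilon$, so Lemma 3.3(2) gives
$$\pi(h_-)\le-6,\qquad \pi(h_+)\ge T+6.$$
Equality of the colours gives
$$|d(h_\pm,\kappa g^i)-d(h_\pm,g^i)|<1\qquad(i=0,1).$$
Fix $i\in\{0,1\}$. If $\pi(\kappa g^i)\ge iT$, apply (4.3) to $(h_-,\kappa g^i)$ at $g^i$. Otherwise apply it to $(\kappa g^i,h_+)$. In both cases we obtain
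$$d(g^i,\kappa g^i)\le C+1.$$

We have $d(1,g_3)\le6L$ and $d(g,g_{T-4})\le8L$. So $\kappa$ moves each of $g_3$ and $g_{T-4}$ by at most $32L+1<a$. Lemma 3.4, with $\alpha=3$ and $\beta=T-4$, shows that $g_4^{-1}\kappa g_4$ commutes with $W_0\cup W_1$. Taking differences, it commutes with $S_0\cup S_1$. By (ii), $\kappa\in Z$.

**Step 4: $PG$ is not virtually cyclic.** By (i), the group $1+M_1$ is infinite, and it embeds in $PG$. The first column $v$ of an element $h\in(1+M_1)Z$ has $v_1=0$, so $\pi(h)=1$. By (4.2), the images of $1+M_1$ and $\langle g\rangle$ are infinite subgroups of $PG$ with trivial intersection. This cannot happen in a virtually cyclic group. ∎

## 5. Linear and unitary groups

We write $E_{ij}$ for the matrix units.

**Proof of the Main Theorem.** Take $p=1$ and $q=n-1$, and let $M_0,M_1$ be the full off-diagonal blocks. Then $1+M_i\le E_n(R)$. Condition (i) of Theorem 4.1 is Lemma 2.1(4).

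For (ii), take the matrices $rE_{1j}$ and $rE_{j1}$ with $j\ge2$ and $r\in F\cup\{1\}$. A matrix commuting with all of them is a scalar matrix whose entry commutes with $F$. By (E2) it is central. ∎

An acylindrically hyperbolic group has the following three properties.

- It is SQ-universal: every countable group embeds in one of its quotients [DGO, §8].
- It has a nontrivial free normal subgroup [DGO, §2.2]. This subgroup is non-abelian by [Os, Corollary 1.5].
- Its space of homogeneous quasimorphisms is infinite-dimensional [BF].

**Corollary 5.1.** Let $R$ be expansive and $n\ge3$. Then $E_n(R)$ is SQ-universal, and its space of homogeneous quasimorphisms is infinite-dimensional. It has a non-abelian free normal subgroup $H$. This subgroup contains no nontrivial elementary transvection, and there is no ideal $I$ with $E_n(R,I)\le H\le C_n(R,I)$.

*Proof.* The first two properties pull back from $PE_n(R)$.

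Let $H_0$ be a non-abelian free normal subgroup of $PE_n(R)$. Its preimage $\widetilde H$ in $E_n(R)$ is a central extension of a free group. So $\widetilde H$ is the direct product of $H_0$ and an abelian group. Hence $H=[\widetilde H,\widetilde H]\cong[H_0,H_0]$ is non-abelian free and normal in $E_n(R)$.

Suppose that $t_{ij}(r)\in H$ with $r\ne0$. Then $t_{il}(r)=[t_{ij}(r),t_{jl}(1)]\in H$ for $l\ne i,j$. These two elements generate a non-cyclic abelian group, which is impossible in a free group. So $E_n(R,I)\le H$ forces $I=0$. But $H$ is not contained in the abelian group $C_n(R,0)=Z$. ∎

Now let $R$ have an involution $r\mapsto\bar r$. Let $\lambda$ be central with $\lambda\bar\lambda=1$, and let $\Lambda$ be a form parameter. The hyperbolic unitary groups $U_{2n}(R,\Lambda)$ are among the groups studied in [P1, P2].

Index the basis by $1,\dots,n,-1,\dots,-n$. The elementary subgroup $EU_{2n}(R,\Lambda)$ contains the short root elements
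$$T_{ij}(r)=1+rE_{ij}-\lambda^{(\operatorname{sgn}j-\operatorname{sgn}i)/2}\,\bar rE_{-j,-i}\qquad(i\ne\pm j).$$
It also contains all matrices
$$\begin{pmatrix}1&0\\c-\lambda c^*&1\end{pmatrix},\qquad\begin{pmatrix}1&c-\lambda^{-1}c^*\\0&1\end{pmatrix},\tag{5.1}$$
where $c\in \mathrm{Mat}_n(R)$ and $c^*$ is the conjugate transpose.

**Theorem 5.2.** Let $R$ be expansive, with $\ell(\bar r)=\ell(r)$ for all $r$. Let $n\ge3$ and $EU_{2n}(R,\Lambda)\le G\le U_{2n}(R,\Lambda)$. Then $PG$ is acylindrically hyperbolic. Moreover, $G$ has a non-abelian free normal subgroup containing no nontrivial short root element.

*Proof.* Apply Theorem 4.1 in $GL_{2n}(R)$ with $p=q=n$, where $1+M_0$ and $1+M_1$ are the two groups in (5.1).

*Condition (i).* The ring $R$ is not commutative. Otherwise an expanding column $(x_1,x_2)^t$ would be annihilated by the nonzero row $(x_2,-x_1)$.

Let $\eta=\lambda^{\pm1}$. There is $s\in R$ with $r=s-\eta\bar s\ne0$. Otherwise $\eta=1$ and the involution is trivial, which makes $R$ commutative. Let $x$ be an $a$-expanding column with $n$ entries. Then $x^*$ is an $a$-expanding row, so $xrx^*$ is $a$-expanding. It equals $c-\eta c^*$ for $c=xsx^*$.

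*Condition (ii).* Take the matrices $T_{ij}(r)-1$ with $i,j$ of opposite signs and $r\in F\cup\{1\}$. When $|i|,|j|,|l|$ are distinct, we have
$$[T_{ij}(r),T_{jl}(1)]=T_{il}(r),\qquad (T_{ij}(r)-1)(T_{jl}(1)-1)=rE_{il}.$$
By the first identity, a matrix commuting with our finite set commutes with all $T_{il}(r)$ for $r\in F\cup\{1\}$. By the second, it commutes with $rE_{il}$ for all these $r$ and all $i\ne\pm l$. So it is a central scalar matrix.

The last assertion is proved as in Corollary 5.1. ∎

## 6. Free algebras and graded domains

**Proof of Theorem A.** Let $\ell$ be the degree. In the free algebra,
$$\ell(fx_1+f'x_2)=\ell(x_1f+x_2f')=\max(\ell(f),\ell(f'))+1,$$
and degrees add under multiplication. So the column $(x_1,x_2)^t$ and the row $(x_1,x_2)$ are $1$-expanding. Their product gives (E1). Finite generation gives (E2), so the Main Theorem applies.

For $k=\mathbb Z$ we have $Z=\{\pm1\}$. An acylindrical action of $PE_n$ therefore gives an acylindrical action of $E_n$. Finally, groups with (TT)/T are not acylindrically hyperbolic [Mi, Proposition 2.3 and §3]. ∎

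**Proof of Theorem C.** (a)⇒(b). Let $\ell$ be the top degree.

Suppose that any two nonzero homogeneous elements have a nonzero common left multiple. Then these elements form a left Ore set. The localization at this set is a $\mathbb Z$-graded ring whose nonzero homogeneous elements are invertible. It is therefore a skew Laurent polynomial ring over a division ring. Such a ring is a Noetherian domain, hence an Ore domain. Clearing denominators shows that $R$ is left Ore, contrary to (a).

So there are nonzero homogeneous elements $b,c$ with $Rb\cap Rc=0$. Choose a homogeneous $z\ne0$ of positive degree, and put $x_1=zcb$ and $x_2=zbc$. These have the same degree $a>0$, and $Rx_1\cap Rx_2=0$. Comparing top components gives
$$\ell(fx_1+f'x_2)=\max(\ell(f),\ell(f'))+a.$$
Thus $(x_1,x_2)^t$ is an expanding column. In the same way, failure of the right Ore condition gives an expanding row. Their product gives (E1), and the Main Theorem applies.

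(b)⇒(c). This is the argument of Corollary 5.1.

(c)⇒(a). This direction follows from known results. We use [P3, Proposition 9(i)]: if $\sigma\in GL_n(R)$ and $\sum_{j<n}\sigma_{1j}r_j=0$, then $t_{12}(r_1)$ is a product of eight $E_n(R)$-conjugates of $\sigma^{\pm1}$.

Suppose that $R$ is right Ore. Let $\sigma$ be a non-central element of a normal subgroup $H$ of $E_n(R)$. If $\sigma$ is diagonal, then some $[\sigma,t_{ij}(r)]$ is a nontrivial elementary transvection in $H$. Otherwise, after conjugating by a signed permutation matrix in $E_n(R)$, we may assume that $\sigma_{12}\ne0$. The Ore condition gives $r_1\ne0$ and $r_2$ with $\sigma_{11}r_1+\sigma_{12}r_2=0$. Then $t_{12}(r_1)\in H$.

The left Ore case follows from the inverse-transpose isomorphism $GL_n(R)\to GL_n(R^{\mathrm{op}})$. ∎

## 7. A simple ring

**Proof of Theorem B.** Let $k$ be a prime field, and let $K=k(t_1,t_2,\dots)$ be the rational function field in countably many variables. Enumerate its elements as $c_1,c_2,\dots$. Define $k$-derivations $\delta_1,\delta_2$ of $K$ by
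$$\delta_1(t_i)=t_{i+1},\qquad\delta_2(t_i)=\begin{cases}c_j&\text{if }i=j^2+j\text{ for some }j\ge1,\\t_{i^2}&\text{otherwise.}\end{cases}$$
Let $R\subset\operatorname{End}_k(K)$ be the ring generated by $\delta_1$, $\delta_2$ and the multiplications by elements of $K$.

*Generators.* In $R$ we have $\delta_ic-c\delta_i=\delta_i(c)$ for $c\in K$. So the subring generated by $t_1,\delta_1,\delta_2$ contains all $t_i$, and then all $c_j$. It is therefore equal to $R$.

*A basis.* The same relation shows that, for a word $w$ in $\delta_1,\delta_2$ and $c\in K$,
$$wc=cw+(\text{a left $K$-linear combination of shorter words}).\tag{7.1}$$
So the words span $R$ as a left $K$-space. We show that they are linearly independent.

Suppose that $\sum_w b_ww=0$, where $b_w\in K$ and the words have length at most $N$. Choose an integer $u>N+1$ so large that all $b_w$ lie in $k(t_1,\dots,t_{i-1})$, where $i=u^2$.

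Let $w(i)$ be the integer obtained from $i$ by letting $\delta_1$ add $1$ and $\delta_2$ square. For every word of length at most $N$, we have
$$w(i)=j^2+c\qquad\text{with } j\ge u \text{ and } 0\le c\le N<j.$$
Here $c$ is the number of letters $\delta_1$ at the left end of $w$. Such an integer is never of the form $j'^2+j'$. By induction on the length of $w$, it follows that $w(t_i)=t_{w(i)}$.

The integer $w(i)$ determines $j$ and $c$. If $j=u$, then $w=\delta_1^c$. Otherwise $w=\delta_1^c\delta_2w'$ with $w'(i)=j$. By induction, the map $w\mapsto w(i)$ is injective on words of length at most $N$.

Applying the relation to $t_i$ gives $\sum_wb_wt_{w(i)}=0$. The variables $t_{w(i)}$ are distinct and do not occur in any $b_w$. So all $b_w$ vanish.

*Length.* Let $\ell(\sum b_ww)$ be the greatest length of a word with $b_w\ne0$. By (7.1), leading terms multiply as in the free algebra $K\langle x_1,x_2\rangle$. Hence $R$ is a domain, and the column $(\delta_1,\delta_2)^t$ and the row $(\delta_1,\delta_2)$ are $1$-expanding.

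An element of $R$ commuting with $K$ is a $K$-linear endomorphism of $K$, so it lies in $K$. In particular, central units have length $0$. Thus $\ell$ is a length function and (E1) holds. Finite generation gives (E2).

*Simplicity.* In a nonzero ideal, choose a nonzero element $r$ of least length. By (7.1), $rc-cr$ is shorter than $r$ for every $c\in K$, so it is zero. Hence $r\in K$, and $r$ is a unit.

The Main Theorem and Corollary 5.1 now give everything except the number of normal subgroups. There are $2^{\aleph_0}$ isomorphism types of finitely generated groups, and a countable group contains only countably many of them. So the countable SQ-universal group $E_n(R)$ has $2^{\aleph_0}$ normal subgroups. ∎

## 8. Group rings

We study extremal elements of supports, as Avramidi and Delzant do in [AD].

**Proof of Theorem D.** By [Os, Theorem 1.2], $\Gamma$ acts acylindrically and non-elementarily on a hyperbolic Cayley graph. Write $|\gamma|$ for word length, $\operatorname{dist}$ for the word metric, and $(\gamma,\eta)$ for the Gromov product based at $1$.

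By [Hu, Lemma 5.6], there are pairwise non-commensurable loxodromic elements $f_1,\dots,f_{24}$ such that $\langle f_i\rangle$ is the maximal virtually cyclic subgroup containing $f_i$. By [DGO, §6.1, in particular the proof of Theorem 6.8], they have the following properties.

- **(S1)** An element commuting with a nonzero power of $f_i$ lies in $\langle f_i\rangle$. Also $\langle f_i\rangle\cap\langle f_j\rangle=1$ for $i\ne j$.
- **(S2)** For every $\varepsilon$ there is $\rho$ with the following property. If $|u|\le\varepsilon$, $|f_i^b|\ge\rho$ and $\operatorname{dist}(f_i^b,uf_j^c)\le\varepsilon$, then $i=j$ and $u\in\langle f_i\rangle$.

Suppose that $r\in k\Gamma$ commutes with $f_1$ and $f_2$. Its finite support is invariant under conjugation by both, so (S1) gives $r\in k$. This proves (E2) and shows that the centre of $k\Gamma$ is $k$. Hence
$$\ell(r)=\max\{|\gamma|:\gamma\in\operatorname{supp}r\}$$
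is a length function.

It remains to prove (E1). Let $N$ be large. Below, $O(1)$ denotes a quantity bounded independently of $N$ and of the rows and columns considered.

Choose positive powers $p_i$ of $f_i$ with $|p_i|=N+O(1)$, and put $w_i=p_ip_{i+12}$ for $1\le i\le12$. The subgroups $\langle f_i\rangle$ are quasi-geodesics. So (S2) with $u=1$ gives $(f_i^b,f_j^c)=O(1)$ for $i\ne j$. By hyperbolicity, for large $N$,
$$|w_i|=2N+O(1),\qquad(w_i,w_j)=O(1),\qquad(w_i^{-1},w_j^{-1})=O(1)\qquad(i\ne j).\tag{8.1}$$
Split the twelve elements $w_i$ into four triples. Let $m$ be the $2\times2$ matrix whose entries are the sums of these triples.

Let $\varphi$ be a nonzero row and $v$ a nonzero column. Choose $\gamma$ with $|\gamma|=\ell(\varphi)$ in the support of an entry of $\varphi$, say the $r$-th. Choose $\gamma'$ with $|\gamma'|=\ell(v)$ in the support of an entry of $v$, say the $s$-th.

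By (8.1) and hyperbolicity, $(\gamma^{-1},w_i)=O(1)$ for all but at most one $i$. Likewise $(w_i^{-1},\gamma')=O(1)$ for all but at most one $i$. So one of the three elements $w_i$ occurring in $m_{rs}$ satisfies both bounds. For large $N$, the element $\omega=\gamma w_i\gamma'$ then satisfies
$$|\omega|=|\gamma|+2N+|\gamma'|+O(1).\tag{8.2}$$

We check that $\omega$ does not cancel in $\varphi mv$. Suppose that $\omega=\eta w_j\eta'$ with $|\eta|\le|\gamma|$ and $|\eta'|\le|\gamma'|$. By (8.2), $|\eta|=|\gamma|+O(1)$ and $|\eta'|=|\gamma'|+O(1)$. The two broken geodesics with vertices
$$1,\ \gamma,\ \gamma p_i,\ \gamma w_i,\ \omega\qquad\text{and}\qquad1,\ \eta,\ \eta p_j,\ \eta w_j,\ \omega$$
both have length $|\omega|+O(1)$. So their vertices lie within $O(1)$ of a geodesic from $1$ to $\omega$. Corresponding vertices have the same distance from $1$ up to $O(1)$, and hence are $O(1)$ apart. With $u=\gamma^{-1}\eta$, this says
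$$|u|=O(1),\qquad\operatorname{dist}(p_i,up_j)=O(1),\qquad\operatorname{dist}(w_i,uw_j)=O(1).$$

For large $N$, (S2) gives $j=i$ and $u\in\langle f_i\rangle$. Then $u$ commutes with $p_i$, so the third estimate becomes $\operatorname{dist}(p_{i+12},up_{i+12})=O(1)$. By (S2) again, $u\in\langle f_{i+12}\rangle$. By (S1), $u=1$. Thus $\eta=\gamma$ and $\eta'=\gamma'$.

Since $w_i$ occurs in only one entry of $m$, the coefficient of $\omega$ in $\varphi mv$ is a product of two nonzero elements of $k$. By (8.2),
$$\ell(\varphi mv)\ge\ell(\varphi)+\ell(v)+2N-O(1).$$
So $m$ is expanding for large $N$, and the Main Theorem applies. ∎

Reversal of words preserves $\ell$ on a free algebra, and $\gamma\mapsto\gamma^{-1}$ preserves $\ell$ on $k\Gamma$. So Theorem 5.2 applies to the rings of Theorems A and D with these involutions.
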